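\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Complete mode locking for circle maps with arbitrary critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a $C^\infty$ circle homeomorphism $f$ has a critical point, flat or not, then $f+t$ has a rational rotation number for almost every $t$. The new ingredient needs no smoothness: if the irrational parameters have positive measure, then $f$ and $f^{-1}$ are H\"older continuous with every exponent below $1/3$. We also show that Denjoy's theorem holds for almost every $t$, for every $f$. The method is potential theory in the parameter, applied to a modification of Arnold's complex rotation number.
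\end{abstract}
\tableofcontents

\section{Introduction}

Let $\mathcal M$ be the set of continuous non-decreasing maps $f:\R\to\R$ with $f(x+1)=f(x)+1$. We use the same letter for the induced map of $\R/\Z$. Consider the family
$$f_t(x)=f(x)+t,\qquad t\in\R,$$
and its rotation number
$$\rho(t)=\lim_{n\to\infty}\frac{f_t^{\,n}(x)-x}{n}.$$
The parameter $t$ is \emph{mode locked} if $\rho(t)$ is rational. We write
$$E(f)=\{t\in\R:\ \rho(t)\notin\mathbb Q\}.$$
Mode locking is \emph{complete} if $E(f)$ has Lebesgue measure zero.

The size of $E(f)$ depends on the singularities of $f$. Arnold \cite{Ar61} proved that $E(f)$ has positive measure for analytic maps close to a rotation, and Herman \cite{He77} proved this for all $C^3$ diffeomorphisms. For such diffeomorphisms Tsujii \cite{Ts92} showed that almost every $f_t$ is either mode locked or differentiably conjugate to a rotation. For maps with a cubic critical point, Jensen, Bak and Bohr \cite{JBB83} observed numerically that mode locking is complete. \'Swi\c{a}tek \cite{Sw88} proved this for smooth homeomorphisms whose critical points are non-flat; see \cite{Kh91} and \cite{GS96} for another approach and for dimension estimates. Boyd \cite{Bo85} and Veerman \cite{Ve89} treated maps that are constant on an interval, under expansion or distortion hypotheses on the complement of the interval.

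These results on singular maps rest on distortion estimates for long compositions. Such estimates can fail at a general flat critical point. Indeed, Yoccoz \cite{Yo84} extended Denjoy's theorem to non-flat critical points, whereas Hall \cite{Ha81} constructed a $C^\infty$ homeomorphism with irrational rotation number and a wandering interval. This leaves the following two questions, to which we know of no earlier answer.

\begin{question}\label{Q1}
Is mode locking complete for every $C^\infty$ circle homeomorphism that is not a diffeomorphism?
\end{question}

\begin{question}\label{Q2}
Can $f_t$ be a Denjoy counterexample for a set of parameters $t$ of positive measure, if $f$ has flat critical points or low regularity?
\end{question}

\subsection{Statement of main results.}

The first theorem answers Question \ref{Q1}. Nothing is assumed about the critical set, which may be infinite, or about the behavior of $f$ near it.

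\begin{theorem}[Smooth case]\label{T1}
Let $f\in\mathcal M$ be of class $C^\infty$. Then $E(f)$ has measure zero if and only if $f'$ vanishes somewhere.
\end{theorem}

We deduce it from the theorems of Herman and \'Swi\c{a}tek and the following result.

\begin{theorem}[General case]\label{T2}
Let $f\in\mathcal M$, and suppose that $E(f)$ has positive measure. Then $f$ is a homeomorphism, and both $f$ and $f^{-1}$ are H\"older continuous with every exponent less than $1/3$.
\end{theorem}

Thus a single interval of constancy, a single flat point, or a single one-sided critical point of order greater than $3$ forces complete mode locking, however the map behaves elsewhere. The same method answers Question \ref{Q2} in the negative.

\begin{theorem}[Almost sure Denjoy theorem]\label{T3}
Let $f\in\mathcal M$. For almost every $t$, either $\rho(t)$ is rational, or there is a homeomorphism $h_t\in\mathcal M$ with $h_t\circ f_t=h_t+\rho(t)$. In the second case $h_t$ is H\"older continuous with every exponent less than $1/2$.
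\end{theorem}

\subsection{Strategy of the proof.}

For $t\in E(f)$ let $\mu_t$ be the invariant probability measure of $f_t$. We fix a short interval $I$ and estimate $\mu_t(I)$ from both sides, for most $t$.

The first step is elementary. If a short interval has large mass, then a small change of $t$ closes up an orbit of small period. Few parameters are that close to being locked, and one obtains $\mu_t(I)\le |f(I)|^{1/2-o(1)}$ (Corollary \ref{c:holder}).

The second step gives a lower bound. For $\im\omega>0$, Arnold \cite{Ar83} glues the two sides of a strip by $x\mapsto f(x)+\omega$ and obtains a torus $\C/(\Z+\tau(\omega)\Z)$. We leave the seam open along $I$ and sew in a disk, which we call the \emph{window}. The size of the window in the flat metric is measured by a holomorphic function $\Phi(\omega)$ without zeros. When $\omega$ is close to a typical point $t\in E(f)$, the whole torus has area at most about $\mu_t(I)^2$, so $\Phi$ is small (Lemma \ref{l:area}). At a fixed $\omega_0$, however, $|\Phi(\omega_0)|$ is bounded below by a power of $|I|$ (Lemma \ref{l:lower}). The positive harmonic function $\im\tau-\log|\Phi|^2$ compares these two statements (Lemma \ref{l:key}). No distortion of an iterate is ever estimated.

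The function $\tau$ and its boundary values were studied for analytic diffeomorphisms by Risler \cite{Ri99} and by Buff and Goncharuk \cite{BG15}. Our upper bound on $\im\tau$ is a length--area estimate in the spirit of \cite{BG15}. The lower bound on $\Phi$ is a two-sided Beurling estimate of the kind used in \cite{BCGJ89}. Exploiting the boundary values of a holomorphic function of the parameter on a set of positive measure is an idea familiar from Kotani theory \cite{Ko84}.

\subsection{The other case: mild singularities.}

Theorem \ref{T2} says nothing about critical points of order at most $3$, or about break points; for the latter see \cite{KV91}. In particular it stops exactly at cubic critical points, and for these we quote \cite{Sw88}. We do not claim that the exponent $1/3$ is optimal. Our proof uses that the parameter enters by a translation, and does not cover general monotone families.

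\section{The conformal geometry of tori with a window}

\subsection{Notations}
\begin{itemize}
\item $|X|$ is the Lebesgue measure of $X\subseteq\R$, and $\|\cdot\|$ is the supremum norm.
\item $\mathbb H$ is the upper half-plane, and $\mathbb L=\{\im\xi\le0\}\cup\{\infty\}$ is the closed lower half-plane.
\item $\Delta_su(x)=u(x+s)-u(x)$.
\item A map $u\in\mathcal M$ is \emph{$(\gamma,B)$-H\"older} if $\Delta_su(x)\le Bs^\gamma$ for all $x\in\R$ and $0\le s\le1$. We always take $0<\gamma<1$ and $B\ge1$.
\item $\D(F;U)=\int_U|\nabla F|^2$ is the Dirichlet energy of a real function $F$ on $U$. It is conformally invariant.
\item $C(\cdots)$ and $c(\cdots)$ are positive constants that depend only on the listed quantities and may change from line to line.
\end{itemize}

\subsection{The Dirichlet energy.}

\begin{lemma}\label{l:torus}
Let $\tau\in\mathbb H$, and let $F\in W^{1,2}_{\rm loc}(\C)$ be a continuous real function such that $F(w+1)=F(w)+1$ and $F(w+\tau)-F(w)$ is constant. Then
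$$\im\tau\le\D\bigl(F;\C/(\Z+\tau\Z)\bigr).$$
\end{lemma}

\begin{proof}
The torus has area $\im\tau$, and the horizontal derivative of $F$ has mean value $1$ on it. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{l:strip}
Let $u,v\in\mathcal M$ be Lipschitz and $(\gamma,B)$-H\"older, and let $0<y\le1$. There is a Lipschitz function $F$ on $\{0\le\im z\le y\}$ such that
$$F(z+1)=F(z)+1,\qquad F(x)=u(x),\qquad F(x+iy)=v(x)\quad(x\in\R),$$
and
$$\D\bigl(F;[0,1]\times[0,y]\bigr)\le C(\gamma,B)\Bigl(y^\gamma+\frac{\|u-v\|^2}{y}\Bigr).$$
\end{lemma}

\begin{proof}
Let $U(x,s)$ and $V(x,s)$ be the averages of $u$ and $v$ over $[x,x+s]$, and set
$$F(x+is)=\Bigl(1-\frac sy\Bigr)U(x,s)+\frac sy\,V(x,y-s).$$
Both partial derivatives of $U$ lie between $0$ and $\Delta_su(x)/s$. Since $\int_0^1\Delta_su\,dx=s$, we have
\begin{equation}\label{e:square}
\int_0^1(\Delta_su)^2\,dx\le Bs^{1+\gamma}.
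\end{equation}
Therefore $\D(U;[0,1]\times[0,y])\le2By^\gamma/\gamma$, and the same holds for $V$. The remaining term in $\nabla F$ has modulus
$$\frac{|U(x,s)-V(x,y-s)|}{y}\le\frac{\|u-v\|+\Delta_yu(x)+\Delta_yv(x)}{y}.$$
By \eqref{e:square}, the integral of its square is at most $3\|u-v\|^2/y+6By^\gamma$.
\end{proof}

\begin{lemma}\label{l:disk}
Let $0<m\le1$. Let $\psi$ be a continuous real function on $\R/2\pi\Z$, of total variation at most $2m$, such that $|\Delta_s\psi|\le Bs^\gamma$ for $0\le s\le\pi$. Then the harmonic extension of $\psi$ to the unit disk has energy at most $C(\gamma,B)\,m^2\log(2/m)$.
\end{lemma}

\begin{proof}
We have $|\Delta_s\psi|\le\min\{m,Bs^\gamma\}$ and $\int_0^{2\pi}|\Delta_s\psi|\,d\theta\le2ms$. By Douglas's formula the energy equals
$$\frac1{2\pi}\iint\frac{|\psi(\theta)-\psi(\theta')|^2}{|e^{i\theta}-e^{i\theta'}|^2}\,d\theta\,d\theta'
\le Cm\int_0^\pi\min\{m,Bs^\gamma\}\,\frac{ds}{s}.$$
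Split the last integral at $s=m^{1/\gamma}$.
\end{proof}

\subsection{Tori with a window.}\label{s:window}

Fix a piecewise affine homeomorphism $g\in\mathcal M$ with finitely many pieces per period, and an interval $I=[a,b]$ of length $r\in(0,1)$ and midpoint $x_*$. Let $r'$ be the length of $g(I)$, and $x_*'$ its midpoint.

For $\omega=t+iy\in\mathbb H$, take the cylinder $\{0\le\im z\le y\}/\Z$ and one copy of $\mathbb L$, the \emph{window}. Make the following identifications:
\begin{itemize}
\item[(G1)] $x\sim g(x)+\omega$ for real $x\notin(a,b)+\Z$;
\item[(G2)] $\xi\sim x_*+r\xi/2$ for $\xi\in\partial\mathbb L$ with $|\xi|\le1$;
\item[(G3)] $\xi\sim x_*'+\omega+r'/(2\xi)$ for $\xi\in\partial\mathbb L$ with $|\xi|\ge1$.
\end{itemize}
They are consistent at $\xi=\pm1$, and the quotient $T_\omega$ is a torus. The gluing maps are M\"obius on finitely many arcs, and each carries the piece on one side of an arc to the outside of the other piece. So they define a complex structure off a finite set of vertices. A neighborhood of a vertex consists of two or three half-disks glued cyclically by bi-Lipschitz maps of radii. It is quasiconformally a disk, so the complex structure extends over the vertex.

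The universal cover $\widetilde T_\omega$ is a stack of copies $S^k$, $k\in\Z$, of the strip $\{0\le\im z\le y\}$. Windows are inserted between the top of $S^{k-1}$ and the bottom of $S^k$, along the intervals $I+n$, $n\in\Z$. We identify $\mathbb L$ with the window attached to the interval $I$ in the bottom of $S^0$. The deck group is generated by the unit translation $\sigma_1$ and by the shift $\sigma_2$ that takes $S^k$ to $S^{k+1}$. There is a conformal isomorphism $H_\omega:\widetilde T_\omega\to\C$, unique up to an additive constant, such that
$$H_\omega\circ\sigma_1=H_\omega+1,\qquad H_\omega\circ\sigma_2=H_\omega+\tau(\omega),\qquad\im\tau(\omega)>0.$$
We define
$$\Phi(\omega)=\frac{dH_\omega}{d\xi}(-i),$$
where $\xi$ is the coordinate of the window $\mathbb L$.

\begin{lemma}\label{l:hol}
The functions $\tau$ and $\Phi$ are holomorphic on $\mathbb H$, and
$$0<|\Phi(\omega)|^2\le\im\tau(\omega).$$
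\end{lemma}

\begin{proof}
The shear $z\mapsto z+(\omega-i)\im z$ on the strips, together with the identity on the windows, respects (G1)--(G3). It defines a quasiconformal map $\Psi_\omega:\widetilde T_i\to\widetilde T_\omega$ that commutes with $\sigma_1$ and $\sigma_2$. Its Beltrami coefficient is $(i-\omega)/(i+\omega)$ on the strips and $0$ on the windows.

Choose the additive constant in $H_\omega$ so that $Q_\omega=H_\omega\circ\Psi_\omega\circ H_i^{-1}$ fixes $0$. Then $Q_\omega$ also fixes $1$, and its Beltrami coefficient depends holomorphically on $\omega$. By the Ahlfors--Bers theorem \cite{AB60}, $Q_\omega(w)$ is holomorphic in $\omega$ for every $w$. Hence so are $\tau(\omega)=Q_\omega(\tau(i))$ and $H_\omega(\xi)=Q_\omega(H_i(\xi))$ for $\xi\in\mathbb L$. By Hartogs's theorem $H_\omega(\xi)$ is jointly holomorphic for $\im\xi<0$, so $\Phi$ is holomorphic.

Since $H_\omega$ is univalent, $\Phi\ne0$. The disk $\{|\xi+i|<1\}$ embeds in $T_\omega$, and its image under $H_\omega$ has area at least $\pi|\Phi(\omega)|^2$. The flat area of $T_\omega$ is $\im\tau(\omega)$.
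\end{proof}

\subsection{The size of the window.}

The constant in the next lemma does not depend on $g$.

\begin{lemma}\label{l:lower}
Let $\omega_0\in\mathbb H$ and $y_0=\im\omega_0\le1$. Suppose that $r,r'\le y_0/2$, and put $\ell=\log(8/r)$ and $\ell'=\log(8/r')$. Then
$$\log\frac1{|\Phi(\omega_0)|}\le\frac{2\ell\ell'}{\ell+\ell'}+C(y_0).$$
\end{lemma}

\begin{proof}
Write $H=H_{\omega_0}$, and let $w_0=H(-i)$ be the image of the point $-i$ of the window.

\emph{A disk containing the image of the core.}
The window coordinate $\xi$ continues analytically into two half-disks. It continues by $\xi=2(z-x_*)/r$ into $\{z\in S^0:|z-x_*|<r/2\}$, and by $\xi=r'/(2(z-x_*'-\omega_0))$ into $\{z\in S^{-1}:|z-x_*'-\omega_0|<r'/2\}$. In this way the simply connected domain
$$W=\widehat{\C}\setminus\{e^{i\theta}:0\le\theta\le\pi\}$$
embeds conformally in $\widetilde T_{\omega_0}$. The \emph{core} $K=\{|\xi|\le1/2\}\cup\{|\xi|\ge2\}$ is a compact subset of $W$. By Koebe's distortion theorem there is an absolute constant $C_0$ with
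$$|H-w_0|\le d:=C_0|\Phi(\omega_0)|\quad\text{on }K.$$

\emph{The distance to the midlines.}
The map $H$ is univalent on $S^0$ and $H(z+1)=H(z)+1$. So $|H'|\ge1$ at some point of the midline $\{\im z=y_0/2\}$. By periodicity and Koebe's distortion theorem, $|H'|\ge c(y_0)$ on the whole midline. Since $w_0\notin H(S^0)$, the one-quarter theorem gives $d_0=c(y_0)$ such that $|H-w_0|\ge d_0$ on the midline of $S^0$. The same holds on the midline of $S^{-1}$.

\emph{Comparison of energies.}
If $d\ge d_0$ we are done. Otherwise let $\chi$ be the function
$$\frac{\log(|H-w_0|/d)}{\log(d_0/d)}$$
truncated to take values in $[0,1]$. It vanishes on $K$, equals $1$ on both midlines, and has energy $2\pi/\log(d_0/d)$ on $\widetilde T_{\omega_0}$.

The coordinate $\zeta=\tanh\bigl(\pi(z-x_*)/(2y_0)\bigr)$ maps the lower half of $S^0$ onto the upper half of the unit disk, and the midline onto the semicircle. If $|\zeta|\le r/(8y_0)$, then
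$$|z-x_*|\le\frac{4y_0}{\pi}|\zeta|\le\frac r4,$$
so $z\in K$. Thus $\chi$ passes from $0$ to $1$ along every radial segment of the half-annulus $r/(8y_0)<|\zeta|<1$. By the Cauchy--Schwarz inequality on these segments, the energy of $\chi$ on the lower half of $S^0$ is at least $\pi/\log(8y_0/r)\ge\pi/\ell$.

In the same way its energy on the upper half of $S^{-1}$ is at least $\pi/\ell'$. These two regions have disjoint interiors, so
$$\frac{2\pi}{\log(d_0/d)}\ge\frac\pi\ell+\frac\pi{\ell'}.$$
This is the required inequality.
\end{proof}

\section{Dynamics at irrational parameters}

From now on $f\in\mathcal M$ is fixed and $E=E(f)$.

\subsection{Invariant measures}

We use the following standard facts of Poincar\'e's theory, which hold for all maps in $\mathcal M$.
\begin{itemize}
\item The function $\rho$ is continuous and non-decreasing, and $\rho(t+1)=\rho(t)+1$.
\item If $f_t^{\,q}(x)\ge x+p$ for some $x$, then $\rho(t)\ge p/q$. The same holds with both inequalities reversed.
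\item For $t\in E$, the circle map $f_t$ has a unique invariant probability measure $\mu_t$, and $\mu_t$ has no atoms. Its distribution function $h_t\in\mathcal M$, normalized by $h_t(0)=0$, satisfies
\begin{equation}\label{e:semi}
h_t\circ f_t=h_t+\rho(t).
\end{equation}
\end{itemize}
By uniqueness, $\mu_t$ depends weakly continuously on $t\in E$. As there are no atoms, $t\mapsto h_t(x)$ is continuous on $E$ for each $x$. In particular the sets
$$E_{\gamma,A}=\{t\in E:\ h_t\text{ is }(\gamma,A)\text{-H\"older}\}$$
are Borel. By \eqref{e:semi}, every interval $I$ of length less than $1$ satisfies
\begin{equation}\label{e:upper}
\mu_t(I)=|h_t(f_t(I))|\le A|f(I)|^\gamma\qquad(t\in E_{\gamma,A}).
\end{equation}

\subsection{Closing up orbits}

\begin{lemma}\label{l:closing}
Let $s>0$ and $0<m\le1$. The set of $t\in E\cap[0,1]$ such that $\Delta_sh_t(X)\ge m$ for some $X$ has measure at most $6s/m^2$.
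\end{lemma}

\begin{proof}
Take such $t$ and $X$, and write $\alpha=\rho(t)$ and $h=h_t$. By Dirichlet's theorem there are integers $p$ and $1\le q\le1/m$ with $0<|q\alpha-p|<m$.

Suppose first that $p>q\alpha$. Then
$$h\bigl(f_t^{\,q}(X+s)\bigr)=h(X+s)+q\alpha>h(X)+p=h(X+p),$$
so $f_t^{\,q}(X+s)>X+p$. By monotonicity,
$$f_{t+s}^{\,q}(X+s)\ge f_t^{\,q}(X+s)+s>X+s+p.$$
Hence $\rho(t)<p/q\le\rho(t+s)$. So $t$ lies within distance $s$ to the left of the left endpoint of $\rho^{-1}(p/q)$.

If $p<q\alpha$, then similarly $f_t^{\,q}(X)<X+s+p$ and $f_{t-s}^{\,q}(X)<X+p$. In this case $t$ lies within distance $s$ to the right of the right endpoint of $\rho^{-1}(p/q)$.

Since $\alpha\in[\rho(0),\rho(0)+1]$, there are at most $q+2\le3q$ possible values of $p$ for each $q$. So at most $3/m^2$ pairs $(p,q)$ occur, and each accounts for a set of measure at most $2s$.
\end{proof}

\begin{corollary}\label{c:holder}
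For every $\gamma\in(0,1/2)$, almost every $t\in E$ belongs to $E_{\gamma,A}$ for some positive integer $A$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{l:closing} with $s=2^{-n}$ and $m=2^{-\gamma n}$. The bounds $6\cdot2^{-(1-2\gamma)n}$ are summable. By the Borel--Cantelli lemma, for almost every $t\in E\cap[0,1]$ we have $\|\Delta_{2^{-n}}h_t\|<2^{-\gamma n}$ for all large $n$. Since $h_t$ is monotone, it is then $(\gamma,A)$-H\"older for some $A$. Finally, $E$ and $h_t$ are $1$-periodic in $t$.
\end{proof}

\subsection{The area of the torus near an irrational parameter}\label{s:model}

Fix an interval $I=[a,b]$ with $0<|I|<1$. For $0<\delta\le1/2$, choose a $\Z$-invariant increasing sequence of nodes $x_j$, with gaps at most $\delta$, that includes $a$ and $b$. Let $g=g_\delta\in\mathcal M$ be affine between consecutive nodes, with
$$g(x_j)=(1-\delta)f(x_j)+\delta x_j.$$
Then $g$ is a homeomorphism that does not depend on $t$, and $\|g_\delta-f\|\to0$ as $\delta\to0$. We only consider $\delta$ with $\|g_\delta-f\|\le1$. Note that
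\begin{equation}\label{e:gI}
\tfrac12|f(I)|\le|g(I)|\le\max\{|f(I)|,|I|\}.
\end{equation}
Let $\tau$ and $\Phi$ be the functions associated with $g$ and $I$ in Section \ref{s:window}.

\begin{lemma}\label{l:area}
Let $t\in E_{\gamma,A}$, $0<y\le1$ and $0<m\le1$, and suppose that $\mu_t(I)\le m$. Put $\epsilon(\delta)=2A\delta^\gamma+A\|g_\delta-f\|^\gamma$. Then
$$\im\tau(t+iy)\le C(\gamma,A)\Bigl(y^\gamma+\frac{\epsilon(\delta)^2}{y}+m^2\log\frac2m\Bigr).$$
\end{lemma}

\begin{proof}
Write $h=h_t$, $\alpha=\rho(t)$ and $\omega=t+iy$. We construct a test function for Lemma \ref{l:torus}.

\emph{Boundary values.}
Let $u\in\mathcal M$ be affine between consecutive nodes, with $u(x_j)=h(x_j)$. Define $v\in\mathcal M$ by
\begin{equation}\label{e:match}
v(g(x)+t)=u(x)+\alpha.
\end{equation}
Then $v$ is affine between consecutive points $X_j=g(x_j)+t$, and $v(X_j)=h(f_t(x_j))$ by \eqref{e:semi}. If $0\le X_k-X_j\le1$, then
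$$v(X_k)-v(X_j)\le A\bigl(f(x_k)-f(x_j)\bigr)^\gamma\le2A(X_k-X_j)^\gamma.$$
Affine interpolation preserves such a bound inside each cell. An arbitrary interval splits into at most two pieces of cells and one interval between nodes. Hence $v$, and likewise $u$, is $(\gamma,6A)$-H\"older.

Moreover $\|u-h\|\le A\delta^\gamma$. By \eqref{e:match} and \eqref{e:semi},
$$|v(g(x)+t)-h(g(x)+t)|\le|u(x)-h(x)|+|h(f(x)+t)-h(g(x)+t)|.$$
It follows that $\|u-v\|\le\epsilon(\delta)$.

\emph{The strips.}
On $S^0$ let $F$ be the function given by Lemma \ref{l:strip} for $u$ and $v$. On $S^k$ use the same function plus $k\alpha$. By \eqref{e:match}, these definitions agree along the seams (G1). The energy per period is at most $C(\gamma,A)(y^\gamma+\epsilon(\delta)^2/y)$.

\emph{The windows.}
The strips $S^0$ and $S^{-1}$ prescribe on $\partial\mathbb L$ the continuous function
$$u\Bigl(x_*+\frac{r\xi}2\Bigr)\quad(|\xi|\le1),\qquad v\Bigl(x_*'+t+\frac{r'}{2\xi}\Bigr)-\alpha\quad(|\xi|\ge1).$$
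On each of these two arcs it is monotone, with end values $h(a)$ and $h(b)$. So its total variation is $2\mu_t(I)\le2m$.

Parametrize $\mathbb L$ by the closed unit disk, using $\xi=(\zeta-i)/(1-i\zeta)$. The arc $|\xi|\le1$ corresponds to the upper semicircle, where $|d\xi/d\zeta|=2/|1-i\zeta|^2\le1$. On the lower semicircle, $|d(1/\xi)/d\zeta|=2/|1+i\zeta|^2\le1$. Thus Lemma \ref{l:disk} applies with $B=12A$. Let $F$ on $\mathbb L$ be the harmonic extension of these boundary values. Its energy is at most $C(\gamma,A)\,m^2\log(2/m)$.

Extend $F$ to the other windows by $F\circ\sigma_1=F+1$ and $F\circ\sigma_2=F+\alpha$. The resulting function on $\widetilde T_\omega$ is continuous and has locally finite energy on every piece. The seams are analytic arcs and the vertices are isolated, so $F\in W^{1,2}_{\rm loc}$. Now apply Lemma \ref{l:torus} to $F\circ H_\omega^{-1}$.
\end{proof}

\section{The mass of a fixed interval}

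For an interval $I$ with $0<|I|<1$, we set
$$L=\log\frac8{|I|},\qquad L'=\log\frac{16}{|f(I)|},\qquad N(I)=\frac{4LL'}{L+L'},$$
with the convention that $N(I)=4L$ if $|f(I)|=0$. Note that $N(I)$ is always finite. The next lemma is the main estimate of the paper.

\begin{lemma}\label{l:key}
Let $E'\subseteq E_{\gamma,A}$ be a Borel set of positive measure, and let $0<\theta<2$. There are $r_0>0$ and $C_*>0$ with the following property. If $0<|I|\le r_0$, $0<m\le1$, and $\mu_t(I)\le m$ for all $t\in E'$, then
$$\theta\log\frac1m\le N(I)+C_*.$$
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ with $2(1-\eta)^2\ge\theta$. For $0<s\le1$ and $t_0\in\R$, let
$$P(t_0,s)=\frac1\pi\int_{E'}\frac{s\,dt}{(t-t_0)^2+s^2}.$$
Take a density point $t_0\in E'$. Then $P(t_0,s)\to1$ as $s\to0$. Fix $y_0\in(0,1]$ such that $P(t_0,s)\ge1-\eta$ for all $0<s\le y_0$, and put $\omega_0=t_0+iy_0$. Choose $r_0\le y_0/2$ so that $|I|\le r_0$ implies $|f(I)|\le y_0/2$. Below, $C_1,C_2,\dots$ depend only on $\gamma$, $A$, $\eta$ and $y_0$.

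Let $I$ and $m$ be as in the statement. Choose $y\in(0,y_0)$ with $y^\gamma\le m^2$, and then choose $\delta$ with $\epsilon(\delta)^2\le ym^2$. Let $\tau$ and $\Phi$ be associated with $g_\delta$ and $I$ as in Section \ref{s:model}. Lemma \ref{l:area} gives
\begin{equation}\label{e:small}
\im\tau(t+iy)\le C_1m^{2(1-\eta)}\quad\text{for all }t\in E',\qquad\im\tau(\omega_0)\le C_1.
\end{equation}

Consider
$$G(\omega)=\im\tau(\omega)-\log|\Phi(\omega)|^2.$$
By Lemma \ref{l:hol}, $G$ is harmonic on $\mathbb H$, and
$$G\ge\im\tau-\log\im\tau>0.$$
In particular $G\ge-\log\im\tau$. By \eqref{e:small},
$$G(t+iy)\ge\Lambda:=2(1-\eta)\log\frac1m-\log C_1\qquad(t\in E').$$
A positive harmonic function on $\mathbb H$ dominates, on $\{\im\omega>y\}$, the Poisson integral of its values on the line $\{\im\omega=y\}$. Hence
\begin{equation}\label{e:Glow}
G(\omega_0)\ge P(t_0,y_0-y)\max\{\Lambda,0\}\ge(1-\eta)\Lambda\ge\theta\log\frac1m-C_2.
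\end{equation}

On the other hand, by \eqref{e:gI} and the choice of $r_0$, Lemma \ref{l:lower} applies with $\ell=L$ and $\ell'\le L'$. The quantity $\ell\ell'/(\ell+\ell')$ increases with $\ell'$ and is less than $\ell$. Together with \eqref{e:small}, this gives
\begin{equation}\label{e:Gup}
G(\omega_0)\le N(I)+C_3.
\end{equation}
The lemma follows from \eqref{e:Glow} and \eqref{e:Gup}.
\end{proof}

\begin{corollary}\label{c:support}
For every non-degenerate interval $I_0$, the set $\{t\in E:\mu_t(I_0)=0\}$ has measure zero.
\end{corollary}

\begin{proof}
Suppose not. By Corollary \ref{c:holder}, the intersection $E'$ of this set with some $E_{1/4,A}$ has positive measure. Apply Lemma \ref{l:key} with $\theta=1$ to a fixed interval $I\subseteq I_0$ with $0<|I|\le r_0$. Every $m\in(0,1]$ is admissible, so $\log(1/m)\le N(I)+C_*$ for all such $m$. This is impossible.
\end{proof}

\section{The proof of the main theorems}

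\begin{proof}[The proof of Theorem \ref{T3}]
Apply Corollary \ref{c:support} to all intervals with rational endpoints. For almost every $t\in E$, the measure $\mu_t$ gives positive mass to each of them, so $h_t$ is a homeomorphism. It is a conjugacy by \eqref{e:semi}. Its H\"older continuity follows from Corollary \ref{c:holder}, applied to a sequence of exponents increasing to $1/2$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T2}]
Assume that $|E|>0$. If $f$ were constant on an interval, then by \eqref{e:semi} that interval would have zero $\mu_t$-mass for all $t\in E$, contrary to Corollary \ref{c:support}. So $f$ is a homeomorphism.

Fix $\kappa>3$. Since $4/(1+\kappa)<1$, we can choose $\gamma\in(0,1/2)$ and $\theta\in(0,2)$ with
\begin{equation}\label{e:gap}
\theta\gamma>\frac4{1+\kappa}.
\end{equation}
By Corollary \ref{c:holder}, there is $A$ such that $E'=E_{\gamma,A}$ has positive measure. Let $r_0$ and $C_*$ be given by Lemma \ref{l:key}.

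Suppose that there are arbitrarily short intervals $I$ with $|f(I)|\le|I|^\kappa$. For these, $L\le L'/\kappa+\log8$. The function $L\mapsto LL'/(L+L')$ is increasing, with derivative at most $1$, so
$$N(I)\le\frac{4L'}{1+\kappa}+4\log8.$$
By \eqref{e:upper}, when $I$ is short enough we may take $m=A|f(I)|^\gamma$ in Lemma \ref{l:key}. We obtain
$$\theta\gamma L'\le\frac{4L'}{1+\kappa}+C,$$
with $C$ independent of $I$. Since $L'\to\infty$ as $|I|\to0$, this contradicts \eqref{e:gap}. Thus $|f(I)|>|I|^\kappa$ for all sufficiently short intervals $I$, and $f^{-1}$ is H\"older continuous with exponent $1/\kappa$.

Finally, $f_t^{-1}(x)=f^{-1}(x-t)$ is conjugate by a translation to $f^{-1}-t$. Hence $E(f^{-1})=-E(f)$ has positive measure. Applying what we have just proved to $f^{-1}$, we see that $f$ is also H\"older continuous with exponent $1/\kappa$.
\end{proof}

For the last proof we need the following special cases of two published theorems. In both, $f\in\mathcal M$ is of class $C^\infty$.
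\begin{itemize}
\item[(H)] (Herman \cite{He77}) If $f'>0$ everywhere, then $E(f)$ has positive measure.
\item[(S)] (\'Swi\c{a}tek \cite{Sw88}) If the critical points of $f$ on the circle form a non-empty finite set, and $f'''\ne0$ at each of them, then $E(f)$ has measure zero.
\end{itemize}

\begin{proof}[The proof of Theorem \ref{T1}]
If $f'$ has no zero, apply (H). Suppose that $f'$ has a zero. Since $f'\ge0$, we have $f''=0$ at every critical point.

If $f'''(x_0)=0$ at some critical point $x_0$, then Taylor's formula gives
$$f(x_0+r)-f(x_0)=O(r^4)\qquad(r\to0).$$
So $f$ cannot have an inverse that is H\"older continuous with exponent $2/7$. Since $2/7<1/3$, Theorem \ref{T2} shows that $E(f)$ has measure zero.

Otherwise $f'''\ne0$ at every critical point. Then the critical points are isolated, hence finite in number on the circle, and (S) applies.
\end{proof}

\end{document}
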